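\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\K}{\mathcal K}
\newcommand{\B}{\mathcal B}
\newcommand{\E}{\mathcal E}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator*{\osc}{osc}

\begin{document}

\title[The sharp form of generic stickiness]{The sharp form of generic stickiness\\ for nonlocal minimal graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Dipierro, Savin and Valdinoci proved that a planar nonlocal minimal graph with regular exterior datum, if continuous at a boundary point, develops a jump there as soon as the datum is raised far away. We show that in the plane no regularity of the datum is needed. In higher dimension the statement is false for H\"older data, and true whenever the datum is differentiable at the point.

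For $C^{1,\alpha}$ data, in every dimension, we find the exact size of the jump: a positive perturbation of size $t$ produces a jump asymptotic to a positive multiple of $t^{2/(1-s)}$. If $\alpha>\frac{1+s}2$, then for almost every $t$ the graph is discontinuous at all boundary points outside a set of codimension one in the boundary, and this codimension is optimal.

These results rest on a classification of the nonlocal minimal graphs over a half-space with linear exterior datum. We also confirm the conjectured optimality of the $C^{1,\frac{1+s}2}$ regularity at points of boundary continuity.
\end{abstract}

\maketitle

\section{Introduction}

Nonlocal minimal surfaces, defined by Caffarelli, Roquejoffre and Savin in~\cite{CRS}, minimize an interaction between a set and its complement. For $s\in(0,1)$ and $E,\Omega\subseteq\R^{n+1}$, this interaction is the $s$-perimeter
$$\Per_s(E;\Omega):=\iint_{(E\times E^c)\setminus(\Omega^c\times\Omega^c)}\frac{dX\,dY}{|X-Y|^{n+1+s}}.$$
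The set $E$ is $s$-minimal in $\Omega$ if this quantity is finite and cannot be decreased by changing $E$ in $\Omega$. Given an open set $\omega\subset\R^n$, we call $u:\R^n\to\R$ an \emph{$s$-minimal graph in $\omega$} if its subgraph is $s$-minimal in every bounded Lipschitz set $\Omega'\Subset\omega\times\R$. The restriction of $u$ to $\R^n\setminus\omega$ is its \emph{datum}. The planar case is $n=1$.

Even for smooth data, $u$ may jump across $\partial\omega$. This is known as \emph{stickiness}. The results closest to ours are the following.
\begin{itemize}
\item \emph{Existence of jumps:} stickiness was discovered by Dipierro, Savin and Valdinoci in~\cite{DSV17}. For $n=1$, they showed that adding two bumps of small height $t$ to the zero datum produces a jump of at least $t^{(2+\e)/(1-s)}$.
\item \emph{Genericity in the plane:} let $n=1$, and let the datum be $C^{1,\alpha}$ with $\alpha>s$. By \cite[Theorem~1.1]{DSV20a}, continuity at a boundary point is destroyed by every nontrivial nonnegative perturbation of the same class supported away from $\overline\omega$. The proof shows first that continuity implies differentiability, and does not estimate the jump.
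\item \emph{Higher dimension:} suppose that $u$ is continuous at $0\in\partial\omega$ and that, near $0$, the boundary is flat and the datum vanishes. Then $|u(x)|\le C|x|^{(3+s)/2}$, see~\cite{DSV20b} for $n=2$ and \cite[Theorem~1.2]{DSV26} for all $n$. In this special situation the genericity argument of~\cite{DSV20a} therefore applies. It is also proved in~\cite{DSV26} that the trace of $u$ is $C^{1,\gamma}$ near points of discontinuity.
\item \emph{Interior counterparts:} a strict maximum principle in the interior is established in~\cite{DSVmax}, and generic uniqueness and regularity in~\cite{DFV}.
\end{itemize}

This paper addresses three questions: for which data generic stickiness holds, how large the jump is, and on how much of the boundary it occurs. In the plane, the first question has the simplest possible answer.

\begin{theorem}[Generic stickiness in the plane, for arbitrary data]\label{PLANE}
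Let $n=1$ and $\omega=(0,1)$. Let $v_0\le v_1$ be locally bounded measurable functions on $\R\setminus\omega$ that differ on a set of positive measure, and let $u_0,u_1$ be the $s$-minimal graphs with these data. Then
$$\liminf_{x\searrow0}u_0(x)<\limsup_{x\searrow0}u_1(x).$$
\end{theorem}

This contains \cite[Theorem~1.1]{DSV20a}. It removes all regularity assumptions, as well as the assumption on the support of the perturbation.\medskip

We now pass to any dimension $n\ge1$. Let $\omega$ be a bounded open set of class $C^2$, and let $v,\varphi:\R^n\to\R$ be bounded and continuous, with $\varphi=0$ in a neighborhood of $\overline\omega$. For $t\in\R$, let $u_t$ be the $s$-minimal graph in $\omega$ with datum $v+t\varphi$. Its jump at $z\in\partial\omega$ is
$$J(z,t):=\lim_{\omega\ni x\to z}u_t(x)-v(z).$$
The function $J$ is well defined, continuous, and nondecreasing in $t$, see (K1) below. Our main result is the following.

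\begin{theorem}[The sharp stickiness law]\label{LAW}
Let $z\in\partial\omega$ and assume that $J(z,0)=0$.
\begin{itemize}
\item[(i)] If $v$ is differentiable at $z$, $\varphi\ge0$ and $\varphi\not\equiv0$, then $tJ(z,t)>0$ for all $t\ne0$.
\item[(ii)] If $v$ is of class $C^{1,\alpha}$ near $\partial\omega$ for some $\alpha>0$, then, as $t\to0$,
$$J(z,t)=j_+\,(mt)_+^{\frac2{1-s}}-j_-\,(mt)_-^{\frac2{1-s}}+o\big(|t|^{\frac2{1-s}}\big).$$
The constants $j_\pm>0$ depend only on $n$, $s$, $\nabla v(z)$ and the normal to $\partial\omega$ at $z$. The number $m=m_z(\varphi)$ is linear in $\varphi$, and it is positive if $\varphi\ge0$ and $\varphi\not\equiv0$.
\end{itemize}
\end{theorem}

Here $a_\pm:=\max\{\pm a,0\}$. The number $m$ is the coefficient of $\dist(\cdot,\partial\omega)^{\frac{1+s}2}$ at $z$ in the solution of the linearized equation with datum $\varphi$.

When $n\ge2$ the jump can change sign along $\partial\omega$, so points of continuity cannot always be perturbed away. Generically, they are as few as this obstruction permits. Let $\Sigma_t:=\{z\in\partial\omega: J(z,t)=0\}$.

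\begin{theorem}[Generic size of the continuity set]\label{SIZE}
Let $n\ge2$, $\varphi\ge0$ and $\varphi\not\equiv0$. Let $v$ be of class $C^{1,\alpha}$ near $\partial\omega$, with $\alpha>\frac{1+s}2$. Then the sets $\Sigma_t$ are the level sets $\{\tau=t\}$ of a locally Lipschitz function $\tau$, defined on an open subset of $\partial\omega$, and
$$\int_{-T}^T\mathcal H^{n-2}(\Sigma_t)\,dt<+\infty\qquad\text{for all }T>0.$$
Moreover, when $\omega$ is a ball, there is a smooth $v$ for which $\mathcal H^{n-2}(\Sigma_t)>0$ for all small $|t|$.
\end{theorem}

For surfaces in $\R^3$, this says that $u_t$ has finitely many points of boundary continuity for almost every $t$.

One may hope that Theorem~\ref{PLANE} holds in every dimension. It does not.

\begin{theorem}[Stable continuity in higher dimension]\label{PIN}
Let $n\ge2$ and suppose that $\omega\cap B_1=\{x_n>0\}\cap B_1$. For every $d>0$ there are a bounded H\"older continuous function $v$ and a number $t_0>0$ with the following property. If $\psi$ is continuous, $|\psi|\le t_0$ and $\psi=0$ in $B_d$, then the $s$-minimal graph in $\omega$ with datum $v+\psi$ is continuous at the origin.
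\end{theorem}

Thus differentiability cannot be replaced by H\"older continuity in Theorem~\ref{LAW}(i). We do not know whether it can be replaced by Lipschitz continuity.\medskip

The constants $j_\pm$ are the heights of two boundary layers. To describe them, we allow the values $\pm\infty$, and speak in this case of \emph{generalized} graphs. Given a linear function $\ell$, a \emph{global solution} is a generalized $s$-minimal graph in $\R^n_+:=\{x_n>0\}$ with datum $\ell$. It is \emph{trivial} if it is identically $+\infty$ or identically $-\infty$ in $\R^n_+$.

\begin{theorem}[Classification in the half-space]\label{LIOU}
The nontrivial global solutions are exactly
$$\ell(x),\qquad \ell(x)+\lambda h_+(x_n/\lambda),\qquad \ell(x)-\lambda h_-(x_n/\lambda),\qquad\lambda>0.$$
Here $h_\pm\ge0$ are two functions, depending on $\ell$, which vanish on $(-\infty,0]$ and satisfy
$$j_\pm:=h_\pm(0^+)>0,\qquad R^{-\frac{1+s}2}h_\pm(Rx)\to x_+^{\frac{1+s}2}\quad\text{in $L^1_{\rm loc}(\R)$ as }R\to+\infty.$$
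\end{theorem}

No growth condition is assumed. One consequence is that continuity implies differentiability for curved boundaries and general differentiable data (Lemma~\ref{DIFF}). Our estimates also settle the conjecture, made in the Introduction of~\cite{DSV20a}, that the exponent $\frac{1+s}2$ in \cite[Theorem~1.2]{DSV20a} cannot be improved.

\begin{corollary}[Optimality of the boundary exponent]\label{OPT}
There is an $s$-minimal graph $u$ in $(0,1)$, with smooth bounded datum, such that $u=0$ in $[-1,0]$, $u(0^+)=0$, and $u(x)\ge c\,x^{\frac{3+s}2}$ for some $c>0$ and all small $x>0$.
\end{corollary}

The strategy is as follows. Theorem~\ref{PLANE} uses no boundary regularity: we rotate the interior part of the graph, and an inequality on circles shows that the datum always contributes with the right sign. For the results in any dimension, we first classify the homogeneous global solutions by a second variation argument. We then study the difference of two flat graphs. It solves a linear equation whose kernel may degenerate near the jumps, but is close to that of $(-\Delta)^{\frac{1+s}2}$ at larger distances. In the spirit of the large-scale estimates of homogenization~\cite{AL}, we show that $u_t-u_0$ behaves like $mt\,x_n^{(1+s)/2}$ down to the scale $|t|^{2/(1-s)}$. At that scale the slope has order one, and Theorem~\ref{LIOU} identifies the solution. Theorem~\ref{SIZE} compares solutions with different parameters, as is done for generic regularity in the obstacle problem~\cite{FRS}.\medskip

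The paper is organized as follows. Section~\ref{S:PRE} collects known results and two consequences of them. Theorem~\ref{PLANE} is proved in Section~\ref{S:ROT}. Section~\ref{S:CONE} deals with cones, Section~\ref{S:LIN} with differences of flat graphs, and Section~\ref{S:LAY} with Theorem~\ref{LIOU}. Theorems~\ref{LAW} and~\ref{SIZE} and Corollary~\ref{OPT} are proved in Section~\ref{S:LAW}, and Theorem~\ref{PIN} in Section~\ref{S:PIN}. Two technical proofs about linear equations are placed in Appendices~\ref{A:LIN} and~\ref{A:UNI}.

\section{Preliminaries and boundary blow-up analysis}\label{S:PRE}

We write $x=(x',x_n)\in\R^n$ and $X=(x,x_{n+1})\in\R^{n+1}$. Balls are denoted by $B_r$ in $\R^n$ and by $\B_r$ in $\R^{n+1}$. We set $\Omega_+:=\R^n_+\times\R$ and
$$\sigma:=\frac{1+s}2\in\Big(\frac12,1\Big),\qquad\K(X):=|X|^{-n-2\sigma}.$$
The nonlocal mean curvature is $H_E(X):=\mathrm{p.v.}\int(\chi_{E^c}-\chi_E)(Y)\,\K(X-Y)\,dY$. Sets are identified with their measure theoretic interior. Domains $\omega$ are of class $C^2$. We use the following known facts.

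\begin{itemize}
\item[(K1)] If $\omega$ is bounded, each locally bounded measurable datum determines a unique $s$-minimal graph, which is bounded in $\omega$. Ordered data give ordered graphs~\cite{CL}. If the datum is continuous, the graph is uniformly continuous in $\omega$~\cite{DSV16}.

\item[(K2)] A locally bounded $s$-minimal graph $u$ is smooth in $\omega$. On compact subsets its derivatives are bounded in terms of a local bound for $u$ \cite{CC,FV,BFV}. Among locally bounded functions that are smooth in $\omega$, minimality is equivalent to the vanishing of the curvature
$$2\,\mathrm{p.v.}\!\int F\Big(\frac{u(x)-u(y)}{|x-y|}\Big)\frac{dy}{|x-y|^{n+s}},\qquad F(r):=\int_0^r\frac{dq}{(1+q^2)^{\frac{n+2\sigma}2}},$$
at all $x\in\omega$. Moreover $u\in W^{s,1}(\omega\cap B_R)$ for all $R$, and the equation holds weakly, against all bounded $\xi\in W^{s,1}(\R^n)$ that have bounded support and vanish outside $\omega$~\cite{CL}.

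\item[(K3)] Let $E$ be the subgraph of a generalized $s$-minimal graph in $\omega$, or its complement. Then $E$ is $s$-minimal also in the bounded Lipschitz subsets of $\omega\times\R$ that reach $\partial\omega\times\R$ \cite[Theorem~1.7]{Lom}. Let $X\in\overline E$ and $E\cap\B_r(X)\subset\omega\times\R$. Then $|E\cap\B_r(X)|\ge cr^{n+1}$. If in addition $E$ has an exterior tangent ball at $X$, then $H_E(X)\le0$ \cite[Theorems~4.1 and~5.1]{CRS}.

\item[(K4)] Let $u_k$ be generalized $s$-minimal graphs in $\omega_k$. Assume that $\omega_k\to\R^n_+$ locally in $C^2$ and that $\sup_{B_R\setminus\omega_k}|u_k-\ell|\to0$ for all $R$. Then a subsequence of the subgraphs converges in $L^1_{\rm loc}$ to the subgraph of a global solution $U$ \cite[Section~3]{CRS}. In this situation we write $u_k\to U$.

\item[(K5)] If $U$ is a global solution and $U(R_k\,\cdot)/R_k\to U_\infty$ with $R_k\to+\infty$, then the subgraph of $U_\infty$ is a cone. This follows from the monotonicity formula \cite[Sections~8 and~9]{CRS}. The formula holds at the origin because its radial competitors preserve $\Omega_+$ and the datum, as observed in \cite[proof of Lemma~2.2]{DSV20a}.

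\item[(K6)] Suppose that the datum is continuous and that the trace of $u$ at $z\in\partial\omega$ differs from it. Near the point of the trace above $z$, the boundary of the subgraph is a hypersurface of class $C^{1,\sigma}$ \cite[Theorem~1.1]{CDS}.
\end{itemize}

By (K2), the difference $w=\tilde u-u$ of two locally bounded $s$-minimal graphs satisfies
\begin{equation}\label{weak}
\iint K(x,y)\,(w(x)-w(y))\,(\xi(x)-\xi(y))\,dx\,dy=0
\end{equation}
for all $\xi$ as in (K2), where, with $u^q:=u+qw$,
$$K(x,y):=\int_0^1\K\big(x-y,\,u^q(x)-u^q(y)\big)\,dq\ \le\ |x-y|^{-n-2\sigma}.$$

Throughout, $\ell(x)=p\cdot x$, and constants may depend on $n$, $s$ and a bound for $|p|$.

\begin{lemma}\label{SUP}
Let $u$ be a generalized $s$-minimal graph in $\omega$. Assume that $|u-\ell|\le\lambda R$ in $B_{2R}\setminus\omega$ and that $\int_{B_{2R}}\min\{|u-\ell|,R\}\le\lambda R^{n+1}$. If $\lambda$ is small, then $|u-\ell|\le C\lambda^{\frac1{n+1}}R$ in $B_R$.
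\end{lemma}

\begin{proof}
Let $R=1$ and $h:=C_1\lambda^{1/(n+1)}\in[2\lambda,1/2]$. Suppose that $u(x)>\ell(x)+h$ for some $x\in B_1$. The ball of radius $ch$ about $(x,\ell(x)+h)$ lies between the graphs of $\ell+h/2$ and $\ell+1$, so it meets the subgraph of $u$ only in $\omega\times\R$. Then (K3) gives $ch^{n+1}\le\lambda$, which is false for large $C_1$. The lower bound is symmetric.
\end{proof}

The next lemma shows that jumps pass to the limit. It is a variant of the sliding argument of \cite[Section~3]{DSV20a}.

\begin{lemma}\label{TRACE}
Let $u_k\to U$ as in {\rm(K4)}. Assume that $U(x)\to j\in[-\infty,+\infty]$ as $x\to0$ in $\R^n_+$. If $x_k\in\omega_k$ and $x_k\to0$, then $u_k(x_k)\to j$.
\end{lemma}

\begin{proof}
Let $E_k,E$ be the subgraphs. By symmetry, it is enough to exclude that $u_k(x_k)<h<j$ along a subsequence. For $q<j$ let
$$I_+(q):=\int_{E\setminus\Omega_+}\K(Y-qe_{n+1})\,dY,\qquad I_-(q):=\int_{\Omega_+\setminus E}\K(Y-qe_{n+1})\,dY<+\infty.$$
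Let $X:=he_{n+1}$, and choose $\rho$ with $\Omega_+\cap\B_{2\rho}(X)\subset E$. Let $d_k$ be the signed distance from $\partial\omega_k\times\R$, positive inside. Let $Y_k$ maximize $d_k(Y)-|Y-(x_k,h)|^2$ on $\overline{\B_\rho(X)}\setminus E_k$. The maximum is positive, so $Y_k\in\omega_k\times\R$. The density estimate gives $d_k(Y_k)\to0$, and hence $Y_k\to X$.

Thus $E_k$ has an interior tangent ball of fixed radius at $Y_k\in\partial E_k$. By (K3), for small $r$,
$$\int_{|Y-Y_k|>r}(\chi_{E_k^c}-\chi_{E_k})(Y)\,\K(Y-Y_k)\,dY\ge-Cr^{1-s}.$$
Letting $k\to+\infty$ and then $r\to0$, we get $I_+(h)\le I_-(h)$. In particular $I_+(h)$ is finite, so $h>0$. On $(0,j)$ the function $I_+$ is strictly decreasing and $I_-$ is nondecreasing. Therefore $H_E(qe_{n+1})=2I_-(q)-2I_+(q)>0$ for $q\in(h,j)$, which contradicts (K3).
\end{proof}

\section{A rotation method, and proof of Theorem~\ref{PLANE}}\label{S:ROT}

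In this section $n=1$, and $R_\phi$ is the counterclockwise rotation by the angle $\phi$ about the origin. In the next lemma, the functions $\fa$ and $\fb$ are arbitrary outside the half-disc $D$, apart from the constraint $\fa+\fb\le1$.

\begin{lemma}\label{ROT}
Let $\rho\in(0,+\infty]$ and $D:=\B_\rho\cap\{x_1>0\}$. Let $u\le\tilde u$ be smooth in $(0,\rho)$, with $u(0^+)=0$. Let $\fa,\fb:\R^2\to[0,1]$ be measurable, with $\fa+\fb\le1$, and with $\fa=\chi_{\{x_2<u\}}$ and $\fb=\chi_{\{x_2>\tilde u\}}$ in $D$. Let $\delta>0$ satisfy
\begin{equation}\label{arc}
R_\phi\big(D\cap\{x_2\le u\}\big)\subseteq D\cap\{x_2\le\tilde u\}\qquad\text{for all }\phi\in[0,\delta).
\end{equation}
Suppose that $X$ and $Y=R_\delta X$ are points of $D\cap\B_{\rho/2}$, on the graphs of $u$ and $\tilde u$ respectively, and that
$$\mathrm{p.v.}\int(1-2\fa(Z))\,\K(X-Z)\,dZ=\mathrm{p.v.}\int(1-2\fb(Z))\,\K(Y-Z)\,dZ=0.$$
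Then
$$\int_{\R^2}\frac{1-\fa(Z)-\fb(Z)}{(|X|+|Z|)^{2+s}}\,dZ\le C\delta\rho^{-s}.$$
\end{lemma}

\begin{proof}
Let $q(Z):=1-\fa(Z)-\fb(R_\delta Z)$. By \eqref{arc}, $q\ge0$ a.e.\ near $X$. Adding the two equations, we thus get $\int q(Z)\K(X-Z)\,dZ=0$, with absolute convergence.

Fix a circle $|Z|=r$ and view all functions on it as periodic functions of the angle. Let $\vartheta_0$ be the angle of $X$, let $\alpha\in(0,\pi)$, and set $I_\alpha:=[\vartheta_0-\alpha,\vartheta_0+\alpha]$. We claim that
\begin{equation}\label{arcs}
\int_{I_\alpha}q\ge-\delta\quad\text{for all }r,\qquad\qquad\int_{I_\alpha}q\ge0\quad\text{for }r<\rho.
\end{equation}
We have $\int_{I_\alpha}q=2\alpha-\int_\R g$, where $g:=\fa\chi_{I_\alpha}+\fb\chi_{I_\alpha+\delta}$. The function $g$ is at most $1$ and is supported in an interval of length $2\alpha+\delta$. This proves the first inequality.

For the second, it suffices to find $\phi\in I_\alpha$ such that $g=0$ on $(\phi,\phi+\delta)$. Let $\mathcal A$ be the set of angles in $[-\pi/2,\pi/2]$ of the points of the circle with $x_2\le u(x_1)$, where $u(0):=0$. It is compact and contains a right neighborhood of $-\pi/2$. If $\mathcal A$ meets $I_\alpha$, take $\phi:=\max(\mathcal A\cap I_\alpha)$. By \eqref{arc}, the arc $(\phi,\phi+\delta)$ lies in $D$ and $\fb=0$ on it, while $\fa\chi_{I_\alpha}=0$ on it by maximality. Otherwise take $\phi:=\vartheta_0-\alpha$. Then $\phi>-\pi/2$ and $\phi+\delta<\vartheta_0+\delta<\pi/2$, so the arc lies in $D$. On it $\fa\chi_{I_\alpha}=0$ and $\chi_{I_\alpha+\delta}=0$. This proves \eqref{arcs}.

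On the circle, $\K(X-Z)$ is a decreasing function $k$ of the angular distance from $\vartheta_0$. Hence
$$\int_{\vartheta_0-\pi}^{\vartheta_0+\pi}q\,k(|\vartheta-\vartheta_0|)\,d\vartheta=k(\pi)\int_{-\pi}^\pi(1-\fa-\fb)\,d\vartheta+\int_0^\pi|k'(\alpha)|\Big(\int_{I_\alpha}q\Big)d\alpha.$$
The last term is nonnegative for $r<\rho$, and at least $-\delta k(0)\ge-C\delta r^{-2-s}$ for $r\ge\rho$. We conclude by integrating against $r\,dr$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{PLANE}]
Suppose that the claim fails. Since $u_0\le u_1$, both functions have the same limit at $0^+$, which we take to be $0$. For $t\in[0,1]$ let $u_t$ have datum $(1-t)v_0+tv_1$. Then $u_t(x)\to0$ as $x\searrow0$, uniformly in $t$. We put $u_t(0):=0$ and
$$A_t:=\{0\le x_1\le1/2,\ x_2\le u_t(x_1)\},\qquad A'_t:=\{0\le x_1\le1/2,\ x_2\ge u_t(x_1)\}.$$
Outside $\omega\times\R$, and within a fixed ball, the region between the graphs of $u_t$ and $u_{t+h}$ has area at least $ch$. It follows that
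\begin{equation}\label{sep}
u_{t+h}-u_t\ge c(a)\,h\quad\text{in }[a,1/2],\qquad\text{for each }a>0.
\end{equation}
Indeed, take $\psi\in C^\infty_c(\omega)$ with $\psi\ge0$ and $\psi=1$ on $[a,1/2]$, and the largest $\lambda\ge0$ with $u_t+\lambda\psi\le u_{t+h}$. Equality holds at a point of the support of $\psi$. There the curvature of $u_t+\lambda\psi$ is at most $C\lambda$, by (K2). It also exceeds that of $u_{t+h}$, which is zero, by at least $ch$.

\emph{Step 1.} Let $\rho:=1/4$. We show that there is $c_0\in(0,1)$ such that
\begin{equation}\label{flow}
R_{c_0\tau}(A_t\cap\B_{\rho/2})\subseteq A_{t+\tau}\qquad\text{whenever }0\le t\le t+\tau\le1.
\end{equation}
Choose $a_1>0$ such that $|(x,u_t(x))|<\rho/4$ for all $x\in[0,a_1]$ and all $t$. Fix $a\in(0,a_1)$, and let $R^t_\phi$ be the rotation about $P_t:=(a,u_t(a))$. Consider the compact set
$$G_t:=A_t\cap\{x_1\ge a\}\cap\overline{\B_\rho(P_t)}.$$
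The slope of $u_t$ on $[a,1/2]$ is bounded uniformly in $t$. Hence there is $h_0(a)>0$ such that $R^t_\phi(G_t\setminus\{P_t\})\subset\{x_1>a\}$ for $0<\phi\le h_0(a)$. We claim that, for a suitable $c_0$ independent of $a$,
\begin{equation}\label{step}
R^t_\phi G_t\cap A'_{t+h}=\varnothing\qquad\text{if }0<h\le h_0(a)\text{ and }0\le\phi\le c_0h.
\end{equation}
If not, let $\delta\in(0,c_0h]$ be the first angle of contact, and let $X\in G_t$ with $Y:=R^t_\delta X\in A'_{t+h}$. By the minimality of $\delta$, the points $X$ and $Y$ lie on the graphs of $u_t$ and $u_{t+h}$, in $\{x_1>a\}$. If $|X-P_t|\ge\rho/2$, both points lie in $\{x_1>a_1\}$. Then \eqref{sep} and the slope bound on $[a_1,1/2]$ give $\delta\ge|X-Y|\ge ch$. If $|X-P_t|<\rho/2$, we apply Lemma~\ref{ROT}, centered at $P_t$, to the subgraph of $u_t$ and the epigraph of $u_{t+h}$. It gives $\delta\ge ch$ as well. In both cases $c$ does not depend on $a$, so \eqref{step} holds with $c_0<c$.

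Now let $X_0\in A_t\cap\B_{\rho/2}\cap\{x_1>a\}$ and $h:=\tau/N\le h_0(a)$. Define $X_{i+1}:=R^{t+ih}_{c_0h}X_i$. Since $|R^t_\phi Z-R_\phi Z|\le\phi|P_t|$, we have
$$|X_i-R_{c_0ih}X_0|\le\max_{t'}|P_{t'}|<\rho/4\qquad\text{for }i\le N.$$
By \eqref{step} and induction, $X_i\in G_{t+ih}$. Letting $a\to0$ and taking closures, we obtain \eqref{flow}.

\emph{Step 2.} Let $\delta_0:=c_0/3$. The sets $A_t$ contain the negative vertical axis and no point of the positive one. Hence, by \eqref{flow} and \eqref{sep}, the graphs of $u_{1/3}$ and $u_{2/3}$ in $\B_{\rho/2}\cap\{x_1>0\}$ lie in the sector $|\vartheta|\le\pi/2-\delta_0$.

For $r<\rho/2$, let $\delta(r)$ be the least $\phi>0$ such that $R_\phi(A_{1/3}\cap\partial\B_r)$ meets $A'_{2/3}$. Again by \eqref{flow} and \eqref{sep}, $\delta(r)\in[\delta_0,\pi]$. This angle is realized by a pair of points on the two graphs. Choose $r_k\to0$ with $\delta(r_k)\to\delta:=\liminf_{r\to0}\delta(r)$, and dilate by $1/r_k$.

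By (K2), along a subsequence, the two graphs converge in $C^2_{\rm loc}((0,+\infty))$ to functions $u\le\tilde u$ whose graphs lie in the same sector. The characteristic functions of the lower subgraph and of the upper epigraph converge weakly-$*$ to some $\fa$ and $\fb$. The pairs of points converge to $X$ and $Y=R_\delta X$ on the unit circle, and the equations at these points pass to the limit. By the choice of $\delta$, \eqref{arc} holds with $\rho=+\infty$. Lemma~\ref{ROT} gives $\fa+\fb=1$ a.e. This is absurd: by \eqref{arc}, every circle contains an arc of angle $\delta$ on which $\fa=\fb=0$.
\end{proof}

\section{Classification of boundary cones}\label{S:CONE}

For $n=1$ the next result is in \cite[Section~4]{DSV20a}, and for $\ell=0$ it corresponds to the results of \cite{DSV20b,DSV26}. Our proof needs no information on the trace. It combines the localized translations of~\cite{SV} and the calibration of \cite{Cab,Pag} with a symmetry of the kernel on cones.

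\begin{proposition}\label{CONE}
A global solution $U$ whose subgraph $E$ is a cone is either trivial or equal to $\ell$.
\end{proposition}

\begin{proof}
\emph{Step 1: linear growth.} Suppose that $e_{n+1}\in\overline E$. By (K3), for all $q>0$,
$$\int_{\Omega_+\setminus E}\K(Y-qe_{n+1})\,dY\le\int_{E\setminus\Omega_+}\K(Y-qe_{n+1})\,dY.$$
The left side is nondecreasing in $q$, and the right side tends to $0$ as $q\to+\infty$. Hence $U$ is trivial. The same holds if $-e_{n+1}\notin E$. We may therefore assume that $|U(x)|\le C|x|$, so that $U$ is smooth in $\{x_n\ne0\}$.

If $n\ge2$, take $e'\in\R^n$ orthogonal to $e_n$, and set $e:=(e',\ell(e'))$ and $f:=e'\cdot\nabla U-\ell(e')$. The function $f$ is homogeneous of degree zero and vanishes in $\{x_n<0\}$. In Steps 2 and 3 we prove that $f\equiv0$.

\emph{Step 2: second variation.} Let $\psi\in C^\infty_c(\B_2)$ be radial and nonnegative, with $\psi=1$ in $\B_1$. For small $|h|$, let $E_h$ be the image of $E$ under $X\mapsto X+h\psi(X)e$. It coincides with $E$ outside $\Omega_+$. Note that $\Per_s(E;\B_2)<+\infty$ by (K3). Changing variables and differentiating under the integral, we see that $\Pi(h):=\Per_s(E_h;\B_2)-\Per_s(E;\B_2)$ is of class $C^2$, and
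\begin{equation}\label{second}
\Pi''(0)=-\iint_{E\times E^c}(e\cdot\nabla_X)(e\cdot\nabla_Y)\big[(\psi(X)-\psi(Y))^2\,\K(X-Y)\big]\,dX\,dY.
\end{equation}

Let $T(X):=x_{n+1}-U(x)$ and $\zeta(X,Y):=\operatorname{sign}(T(X)-T(Y))$. All vertical translates of $E$ have zero curvature in $\Omega_+$. Therefore
$$\iint\zeta(X,Y)\,(g(X)-g(Y))\,\K(X-Y)\,dX\,dY=0$$
for $g\in C^\infty_c(\Omega_+)$. By translation and mollification, this extends to compactly supported $g\in W^{s,1}(\R^{n+1})$ vanishing outside $\Omega_+$. We take $g=\chi_{E_h}-\chi_E$ and use that $|\chi_E(X)-\chi_E(Y)|=-\zeta(X,Y)(\chi_E(X)-\chi_E(Y))$. This gives
$$\Pi(h)=2\iint_{\{X\in E_h,\ Y\notin E_h,\ T(X)>T(Y)\}}\K(X-Y)\,dX\,dY\ge0.$$
Over compact subsets of $\{x_n\ne0\}$, the set $E_h$ is the subgraph of $U-h\psi f+o(h)$.

From now on $X=(x,U(x))$ and $Y=(y,U(y))$. We write $f,\psi$ for the values at $x,X$ and $\bar f,\bar\psi$ for the values at $y,Y$, and we set $d\mu:=\K(X-Y)\,dx\,dy$. By Fatou's Lemma,
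\begin{equation}\label{fatou}
Q:=\iint(f\psi-\bar f\bar\psi)^2\,d\mu\le\Pi''(0)<+\infty.
\end{equation}
Restricting the integral to $y_n<0$, we see that $f\in L^2_{\rm loc}(\R^n)$.

\emph{Step 3: exchange of the radii.} Write $X=r\Theta$ and $Y=\bar r\bar\Theta$, with $|\Theta|=|\bar\Theta|=1$. By homogeneity, $dx$ is the product of $r^{n-1}dr$ and a measure in $\Theta$. Since $|r\Theta-\bar r\bar\Theta|=|\bar r\Theta-r\bar\Theta|$, exchanging $r$ and $\bar r$ preserves $\mu$. It also preserves $f$ and $\bar f$, and it exchanges $\psi$ and $\bar\psi$. Thus $2Q$ is the integral of
\begin{align*}
(f\psi-\bar f\bar\psi)^2+(f\bar\psi-\bar f\psi)^2&=(f^2+\bar f^2)(\psi-\bar\psi)^2+2\psi\bar\psi(f-\bar f)^2\\
&=(f-\bar f)^2(\psi^2+\bar\psi^2)+2f\bar f(\psi-\bar\psi)^2.
\end{align*}
The first line shows that $f\bar f(\psi-\bar\psi)^2\in L^1(\mu)$.

The derivative $e\cdot\nabla\chi_E$ is the measure $f\,dx$ carried by the graph, as one sees on each slice $\{x_n=\text{const}\ne0\}$. In \eqref{second}, we cut off $\K$ smoothly near $0$ and near infinity, integrate by parts, and remove the cutoff by dominated convergence. We obtain $\Pi''(0)=\iint f\bar f(\psi-\bar\psi)^2\,d\mu$. Then \eqref{fatou} and the second line give
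$$\iint(f-\bar f)^2(\psi^2+\bar\psi^2)\,d\mu\le0.$$
So $f$ is constant, and hence zero.

\emph{Step 4: conclusion.} For every $n\ge1$ we now have $U=\ell+c\,(x_n)_+$. If $c\ne0$, then $E$ strictly contains, or is strictly contained in, its tangent half-space at any point of $\partial E\cap\Omega_+$. The curvature there would not vanish, so $c=0$.
\end{proof}

\section{Differences of flat graphs}\label{S:LIN}

Let $u,\tilde u$ be $s$-minimal graphs in $\omega$, both bounded by a multiple of $1+|x|$, and let $w:=\tilde u-u$. The choice $u=\ell$ is allowed. For all $R$ larger than or equal to a given scale, we assume given numbers $\e_R\in(0,1]$ and $b_R\ge0$ such that
\begin{equation}\label{slow}
\e_R\le\e_{R'}\max\{R/R',R'/R\},
\end{equation}
and such that, whenever $\e_R<1$:
\begin{itemize}
\item $|u-\ell|+|\tilde u-\ell|\le\e_RR$ in $B_R$;
\item $\{x_n>\e_RR\}\cap B_R\subseteq\omega\cap B_R\subseteq\{x_n>-\e_RR\}$;
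\item in $B_R\setminus\omega$, $w$ agrees with a Lipschitz function $V$ with $|V|+R|\nabla V|\le b_R$ in $B_R$.
\end{itemize}
Where $\e_R=1$ we take $b_R=0$. Sums over scales $R\ge r$ always run over $R\in\{r,2r,4r,\dots\}$. We set $\theta:=(1-\sigma)/16$, $P(x):=(x_n)_+^\sigma$, and
$$\|w\|_r:=\Big(r^{-n}\int_{B_r}w^2\Big)^{1/2},\qquad a_r=a_r(w):=\frac{\int_{B_r}w}{\int_{B_r}P},$$
$$S_r:=\sum_{R\ge r}\Big(\frac rR\Big)^{1+\sigma}\big(\e_R^\theta\|w\|_R+b_R\big),\qquad N_r:=|a_r|r^\sigma+S_r.$$
The following estimate says that $w$ is close to a multiple of $P$. The error is relative to the size of $w$, even when $w$ is much smaller than $u-\ell$. The proof is given in Appendix~\ref{A:LIN}.

\begin{proposition}\label{LIN}
We have
\begin{equation}\label{exc}
r^{-n}\int_{B_{2r}}|w-a_rP|\le CS_r\qquad\text{and}\qquad\|w\|_r\le CN_r.
\end{equation}
Moreover, if $\e_{8r}\le1/C$, then
\begin{equation}\label{tail}
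\Big|\int_{|y|>8r}K(x,y)\,w(y)\,dy\Big|\le Cr^{-2\sigma}N_r\qquad\text{for }x\in B_r.
\end{equation}
\end{proposition}

It follows from \eqref{exc} that, for all $\rho\ge r$,
\begin{equation}\label{coef}
|a_r-a_\rho|\le C\sum_{r\le R\le\rho}R^{-\sigma}S_R.
\end{equation}
In particular, if $b_R\equiv0$ and $a_R\to0$ as $R\to+\infty$, then
\begin{equation}\label{down}
r^{-\sigma}\|w\|_r\le C\sum_{R\ge r}\e_R^\theta\,R^{-\sigma}\|w\|_R.
\end{equation}

\begin{lemma}\label{ITER}
Let $\sigma\le\beta<\gamma<1+\sigma$, $M>0$ and $r\le R_0$. Assume that $b_R\le MR^\gamma$ for $R\ge r$, and that $\|w\|_R\le MR^\gamma$ for $R>R_0$. Let $\eta$ be the maximum of $\e_R^\theta$ over the scales $r\le R\le R_0$ if $\beta>\sigma$, and the sum of these numbers if $\beta=\sigma$. If $\eta\le\eta_0(\beta,\gamma)$, then at all these scales
$$N_R\le C(\beta,\gamma)\,\mu(R),\qquad\text{where }\mu(R):=|a_r|r^{\sigma-\beta}R^\beta+MR^\gamma.$$
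\end{lemma}

\begin{proof}
Let $\Theta$ be the maximum of $N_R/\mu(R)$ over these scales. Since $R^{-\gamma}\mu(R)$ is nonincreasing, \eqref{exc} gives
$$S_\rho\le CM\rho^\gamma+C\Theta\,\eta_\rho\,\mu(\rho),\qquad\eta_\rho:=\sum_{\rho\le R\le R_0}(\rho/R)^{1+\sigma-\gamma}\e_R^\theta.$$
Since $R^{-\beta}\mu(R)$ is nondecreasing, \eqref{coef} then gives
$$N_R\le|a_r|R^\sigma+C\sum_{r\le\rho\le R}(R/\rho)^\sigma S_\rho\le C\mu(R)\Big(1+\Theta\sum_{r\le\rho\le R}(\rho/R)^{\beta-\sigma}\eta_\rho\Big).$$
In both cases the last sum is at most $C\eta$. Thus $\Theta\le C+C\eta\Theta$.
\end{proof}

\begin{corollary}\label{DECAY}
Let $0\in\partial\omega$, with inner normal $e_n$, and let $\gamma\in(1,1+\sigma)$. Assume that $\sup_{B_R}(|u-\ell|+|\tilde u-\ell|)=o(R)$ and that one can take $b_R=O(R^\gamma)$ as $R\to0$. Then $\|w\|_R\le CR^\gamma$ for $R\le1$. Moreover, the left side of \eqref{tail} is $O(r^{\gamma-2\sigma})$ as $r=2^{-k}\to0$.
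\end{corollary}

\begin{proof}
Given a small $\eta>0$, we can take $\e_R=\min\{1,\eta+R/R_1\}$ for a suitable $R_1>0$. We apply Lemma~\ref{ITER} with $R_0=\eta R_1$, $\beta\in(\sigma,1)$ and $r=2^{-k}\to0$. Since $|a_r|r^{\sigma-\beta}\le Cr^{1-\beta}\to0$, we get $N_R\le CR^\gamma$ for $R=2^{-i}\le R_0$. Both claims follow from Proposition~\ref{LIN}.
\end{proof}

\section{Boundary layers, and proof of Theorem~\ref{LIOU}}\label{S:LAY}

We first show that a nontrivial global solution is determined by one number.

\begin{proposition}\label{UNIQ}
Let $U$ be a nontrivial global solution. There is $a(U)\in\R$ such that $R^{-\sigma}(U-\ell)(R\,\cdot)\to a(U)P$ in $L^1_{\rm loc}$ as $R\to+\infty$. Two nontrivial global solutions with the same value of $a$ coincide.
\end{proposition}

\begin{proof}
By (K5) and Proposition~\ref{CONE}, each limit of $U(R_k\,\cdot)/R_k$ is trivial or equal to $\ell$. If one is trivial, Lemma~\ref{TRACE} with $x_k=x/R_k$ shows that $U$ is trivial. Hence all limits equal $\ell$, and Lemma~\ref{SUP} gives $\sup_{B_R}|U-\ell|=o(R)$ as $R\to+\infty$.

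Let $w:=U-\ell$ and $\beta\in(\sigma,1)$. We apply Lemma~\ref{ITER} with $r$ large, $\e_R$ a small constant, $\gamma\in(1,1+\sigma)$ and $M=R_0^{1-\gamma}$. Letting $R_0\to+\infty$, we get $\|w\|_R\le C_\beta R^\beta$ for $R\ge1$. By Lemma~\ref{SUP}, we may now take $\e_R=\min\{1,CR^{-\kappa}\}$ for $R\ge1$, with a fixed $\kappa\in(0,1)$. Choosing $\beta<\sigma+\kappa\theta$, we get $S_R\le CR^{\sigma-\kappa'}$ with $\kappa'>0$. By \eqref{coef} and \eqref{exc}, $a_R$ has a limit $a(U)$, the stated convergence holds, and $\|w\|_R\le CR^\sigma$.

Now let $w$ be the difference of two solutions with the same $a$. Then $a_R(w)\to0$, and $\Theta:=\sup_{R\ge r}R^{-\sigma}\|w\|_R$ is finite. By \eqref{down}, $\Theta\le Cr^{-\kappa\theta}\Theta$. Taking $r$ large, we find $w=0$.
\end{proof}

Next we perturb a graph that is flat at a boundary point.

\begin{proposition}\label{PERT}
Let $\omega$ be bounded, with $0\in\partial\omega$ and inner normal $e_n$ at $0$. Let $u$ be an $s$-minimal graph in $\omega$ such that
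$$|u(x)-\ell(x)|\le C_0\min\{|x|,|x|^{1+\kappa}\}\qquad\text{in }\R^n,$$
for some $\kappa\in(0,1)$. Let $\varphi$ be bounded, continuous, and zero near $\overline\omega$. For $t\ne0$, let $u_t$ have datum $u+t\varphi$, and set $w:=u_t-u$ and $\delta:=|t|^{1/(1-\sigma)}$. There are $L,C,c,\kappa'>0$, independent of $t$, such that
\begin{equation}\label{pert}
\|w\|_r\le C|t|r^\sigma,\qquad|a_r-a_\rho|\le C|t|\big(\rho^{\kappa'}+(\delta/r)^{\kappa'}\big)\qquad\text{for }L\delta\le r\le\rho\le1.
\end{equation}
If $\varphi\ge0$ and $\varphi\not\equiv0$, then also
\begin{equation}\label{hopf}
a_r/t\ge c\qquad\text{for }L\delta\le r\le c.
\end{equation}
The constants depend on $u$ only through $C_0$, $\kappa$ and a bound for $|p|$.
\end{proposition}

\begin{proof}
We prove that $\|w\|_R\le\Theta|t|R^\sigma$ for all $R\ge L\delta$. Here $\Theta$ is large and $L\ge\Theta^{2/(1-\sigma)}$. For $R\ge1$ this follows from $|w|\le|t|\sup|\varphi|$.

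Suppose that the bound holds for all $R\ge2r$, where $L\delta\le r\le1$. Then it holds for $R\ge r$ with $C\Theta$ in place of $\Theta$. Note that
$$\Theta|t|R^{\sigma-1}=\Theta(\delta/R)^{1-\sigma}\le(\delta/R)^{(1-\sigma)/2}.$$
By Lemma~\ref{SUP}, for $R\ge r$ we can therefore take $b_R=0$ and
$$\e_R=\min\big\{1,\,C\big(R^{\kappa_1}+(\delta/R)^{\kappa_1}\big)\big\},$$
with $C$ and $\kappa_1\in(0,1)$ independent of $\Theta$. Let $\kappa':=\kappa_1\theta$. Splitting the sum in \eqref{down} at $R_0\in(0,1)$, we get
$$r^{-\sigma}\|w\|_r\le C|t|\big(R_0^{-\sigma}+\Theta(R_0^{\kappa'}+L^{-\kappa'})\big).$$
This is at most $\Theta|t|$ if we choose $R_0$ small, then $\Theta$ large, and then $L$ large. The bound follows by induction. With \eqref{slow}, it gives $S_R\le C|t|R^\sigma\e_R^\theta$, and \eqref{coef} completes the proof of \eqref{pert}.

Now let $\varphi\ge0$ and $\varphi\not\equiv0$. Then $w/t\ge0$, and the left side of \eqref{tail} is at least $c|t|$ at all small scales. Fix $\gamma\in(2\sigma,1+\sigma)$. After decreasing $R_0$ and increasing $L$, Lemma~\ref{ITER} applies with $\beta=\sigma$ and $M=C|t|$. For small $\rho=2^kr$, it gives
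$$c|t|\le C\rho^{-2\sigma}N_\rho\le C|a_r|\rho^{-\sigma}+C|t|\rho^{\gamma-2\sigma}.$$
We obtain \eqref{hopf} by taking $\rho$ comparable to a small fixed constant.
\end{proof}

In the setting of Proposition~\ref{PERT}, let $t_k\to0$ and $\delta_k:=|t_k|^{1/(1-\sigma)}$. By (K4), along a subsequence,
\begin{equation}\label{resc}
u_{t_k}(\delta_k\,\cdot)/\delta_k\to U.
\end{equation}
By \eqref{pert} these functions are bounded in $L^2_{\rm loc}$. Hence $U$ is nontrivial and the convergence holds in $L^1_{\rm loc}(\R^n)$. Since $u(\delta_k\,\cdot)/\delta_k\to\ell$, we have $a_R(U-\ell)=\lim_k a_{R\delta_k}(u_{t_k}-u)/|t_k|$. Using \eqref{pert} and letting $R\to+\infty$, we find
\begin{equation}\label{match}
\limsup_{k\to+\infty}\Big|a(U)-\frac{a_\rho(u_{t_k}-u)}{|t_k|}\Big|\le C\rho^{\kappa'}\qquad\text{for every }\rho\in(0,1].
\end{equation}

\begin{proof}[Proof of Theorem~\ref{LIOU}]
We apply the above to $u=\ell$ in a ball, with $\varphi\ge0$, $\varphi\not\equiv0$ and $t_k>0$. By \eqref{hopf} and \eqref{match}, we get a global solution $U_+\ge\ell$ with $a(U_+)>0$. Since $a(\lambda U(\cdot/\lambda))=\lambda^{1-\sigma}a(U)$, we can arrange that $a(U_+)=1$. With $t_k<0$ we similarly get $U_-\le\ell$ with $a(U_-)=-1$. By Proposition~\ref{UNIQ}, the nontrivial global solutions are $\ell$ and the dilations of $U_\pm$.

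If $e'\perp e_n$, then $U_\pm(\cdot+e')-\ell(e')$ is a global solution with the same value of $a$. Hence $U_\pm=\ell\pm h_\pm(x_n)$. After a rotation, the subgraph of $U_\pm$ is the product of $\R^{n-1}$ and the planar subgraph of
$$x_n\mapsto\frac{p_nx_n\pm h_\pm(x_n)}{\sqrt{1+|p'|^2}}.$$
The curvature of the product is a constant multiple of the planar one. By (K2), this function is therefore an $s$-minimal graph in $(0,1)$, with continuous datum. The limit $h_\pm(0^+)$ exists by (K1), and it is positive by Theorem~\ref{PLANE}.
\end{proof}

Since $\frac1{1-\sigma}=\frac2{1-s}$, the limit at the origin from $\R^n_+$ of a nontrivial global solution $U$ is
\begin{equation}\label{jump}
j_+\,a(U)_+^{\frac2{1-s}}-j_-\,a(U)_-^{\frac2{1-s}}.
\end{equation}

\section{The size of the jump, and proofs of Theorems~\ref{LAW} and~\ref{SIZE}}\label{S:LAW}

We return to the setting of Theorem~\ref{LAW}. When working at $z\in\partial\omega$, we choose coordinates in which $z=0$, $v(0)=0$ and the inner normal is $e_n$. We then set $\ell(x):=\nabla v(0)\cdot x$.

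\begin{lemma}[Continuity implies differentiability]\label{DIFF}
Assume that $J(z,t)=0$.
\begin{itemize}
\item[(i)] If $v$ is differentiable at $z$, then $\sup_{B_r}|u_t-\ell|=o(r)$ as $r\to0$.
\item[(ii)] If $v$ is of class $C^{1,\alpha}$ near $\partial\omega$, then $\sup_{B_r}|u_t-\ell|\le Cr^{1+\kappa}$ for $r\le1$, with $\kappa\in(0,1)$. If $\alpha>\sigma$, then also $\|u_t-\ell\|_r\le Cr^{1+\sigma}$. The constants are uniform for $z\in\partial\omega$ and bounded $t$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $r_k\to0$ and $u_t(r_k\,\cdot)/r_k\to U$. By Theorem~\ref{LIOU}, $U$ has a limit at the origin from $\R^n_+$, and this limit is zero only if $U=\ell$. It is zero by Lemma~\ref{TRACE}. Lemma~\ref{SUP} then gives (i).

In case (ii), the same argument applies along any bounded sequence $(z_k,t_k)$ of zeros of $J$, so (i) holds uniformly. We apply Corollary~\ref{DECAY} to the pair $\ell,u_t$, with $b_R=CR^{1+\alpha}$ for small $R$. This gives $\|u_t-\ell\|_R\le C_\gamma R^\gamma$ for $R\le1$, whenever $1<\gamma<1+\min\{\alpha,\sigma\}$. The first claim follows from Lemma~\ref{SUP}.

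We may now take $\e_R=\min\{1,CR^\kappa\}$. If $\alpha>\sigma$, we choose $\gamma>1+\sigma-\kappa\theta$ and obtain $S_r\le Cr^{1+\sigma}$. Since $a_r\to0$ as $r\to0$, \eqref{coef} gives $|a_r|\le Cr$. The second claim follows from \eqref{exc}.
\end{proof}

We also need that $u_t$ is differentiable in $t$. This is proved in Appendix~\ref{A:UNI}.

\begin{lemma}\label{DER}
If $v$ is of class $C^{1,\alpha}$ near $\partial\omega$, then $(u_t-u_0)/t$ converges weakly-$*$ in $L^\infty(\R^n)$ as $t\to0$. The limit $\dot u$ depends linearly on $\varphi$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{LAW}]
(i) By monotonicity, it suffices to exclude that $J(z,t)=0$ for some $t\ne0$. In that case, by Lemma~\ref{DIFF}(i), Corollary~\ref{DECAY} applies to the pair $u_0,u_t$, with $b_R=0$ and $\gamma\in(2\sigma,1+\sigma)$. Hence the left side of \eqref{tail} tends to zero. But $w/t\ge0$ everywhere and $w/t=\varphi$ outside $\omega$, so it is bounded away from zero. This is a contradiction.

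(ii) By Lemma~\ref{DIFF}(ii), Proposition~\ref{PERT} applies to $u=u_0$. By \eqref{pert} and Lemma~\ref{DER}, the limit
$$m:=\lim_{\rho\to0}a_\rho(\dot u)$$
exists and is linear in $\varphi$. By \eqref{hopf}, it is positive if $\varphi\ge0$ and $\varphi\not\equiv0$.

Let $t_k\to0^\pm$, and let $U$ be as in \eqref{resc}. By \eqref{match}, $a(U)=\pm m$. By Lemma~\ref{TRACE}, $J(z,t_k)/\delta_k$ converges to the number in \eqref{jump}. Since $\delta_k=|t_k|^{2/(1-s)}$ and the sequence is arbitrary, this is the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{SIZE}]
By Theorem~\ref{LAW}(i), for each $z$ there is at most one $t=\tau(z)$ with $J(z,t)=0$, and $J(z,\cdot)$ changes sign there. Since $J$ is continuous, the domain of $\tau$ is open, $\tau$ is continuous, and the sets $\{|\tau|\le T\}$ are compact.

Take two nearby points $z=0$ and $\tilde z$ in such a set, with $t:=\tau(z)\ne\tilde t:=\tau(\tilde z)$. We apply Proposition~\ref{PERT} to $u=u_t$; its constants are uniform by Lemma~\ref{DIFF}. Let
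$$r:=|z-\tilde z|+L|\tilde t-t|^{\frac2{1-s}}.$$
The first order Taylor polynomials of $v$ at $z$ and $\tilde z$ differ by at most $Cr^{1+\sigma}$ in $B_r$. Hence Lemma~\ref{DIFF}(ii), used at both points, gives $\|u_{\tilde t}-u_t\|_r\le Cr^{1+\sigma}$. By \eqref{hopf},
$$c\,|\tilde t-t|\le|a_r(u_{\tilde t}-u_t)|\le Cr=C|z-\tilde z|+CL|\tilde t-t|^{\frac2{1-s}}.$$
The last term can be absorbed, so $\tau$ is locally Lipschitz. The integral bound follows from the coarea formula.

For the example, let $\omega=B_1$. Let $\psi\in C^\infty_c(\R^n\setminus\overline{B_2})$ be nonzero, odd in $x_1$, and nonnegative for $x_1>0$. At the zero datum the linearized operator is a multiple of $(-\Delta)^\sigma$, and the Poisson kernel of the ball~\cite{BGR} gives
$$m_z(\psi)=c\int\frac{\psi(y)\,dy}{(|y|^2-1)^\sigma\,|y-z|^n}.$$
This is positive at $z=e_1$ and negative at $z=-e_1$. Take $v:=\lambda\psi$ with $\lambda>0$ small. By Theorem~\ref{LAW}(ii) and continuity, $J(e_1,t)>0>J(-e_1,t)$ for small $|t|$. Then the compact set $\Sigma_t$ avoids $\pm e_1$ and meets every meridian joining them. So it has a Lipschitz projection onto the equator, and $\mathcal H^{n-2}(\Sigma_t)>0$.
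\end{proof}

\begin{proof}[Proof of Corollary~\ref{OPT}]
Let $\varphi\not\equiv0$ be smooth, bounded, nonincreasing, and zero on $[-1,+\infty)$. Consider the datum equal to $-t\varphi$ on $(-\infty,0]$ and to $\e$ on $[1,+\infty)$. By Theorem~\ref{PLANE}, $u(0^+)<0$ for $t=1$ and $\e=0$, and hence for $t=1$ and some $\e>0$. For this $\e$ and $t=0$, we have $u(0^+)>0$. We fix $t\in(0,1)$ such that $u(0^+)=0$. Note that $u\le\e$.

We claim that $u$ is nondecreasing. Let $\bar u$ be the continuous extension of $u|_{(0,1)}$ to $[0,1]$. Suppose that the minimum $\mu$ of $\bar u(x+h)-\bar u(x)$, over $0\le x\le x+h\le1$, is negative, and let $x,h$ attain it. Then $u(\cdot+h)-\mu\ge u$ in $\R$, with strict inequality far away. The two subgraphs touch at $(x,\bar u(x))$. Both have zero curvature there, because for smooth data the equation holds on the closure of the interior graph \cite[Theorem~1.4]{DSV20a}. This is impossible, and the claim follows.

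Hence $u(\cdot+h)\ge u+h\psi$ for small $h>0$, where $\psi\ge0$ is a nonzero continuous function with compact support in $\{\varphi'<0\}$. By (K1), $u(\cdot+h)$ lies above the $s$-minimal graph in $(0,1/2)$ with datum $u+h\psi$. By Lemma~\ref{DIFF} and \eqref{hopf}, for each small $r$ and all sufficiently small $h$,
$$\int_{-r}^r\big(u(x+h)-u(x)\big)\,dx\ge c\,h\,r^{1+\sigma}.$$
Dividing by $h$ and letting $h\to0$, we get $u(r)\ge cr^{1+\sigma}$.
\end{proof}

\section{Stable continuity, and proof of Theorem~\ref{PIN}}\label{S:PIN}

In the example, the exterior set is tangent to the vertical wall at the origin. It touches the wall only along a narrow cone, and elsewhere it is separated from the wall by a thin gap. The gap is too thin to create infinite curvature at the origin, but thick enough to prevent the interior set from climbing past it.

\begin{proof}[Proof of Theorem~\ref{PIN}]
Fix $\beta\in(2\sigma,4\sigma^2)$, and then $\gamma\in(1,2\sigma)$ so close to $2\sigma$ that
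\begin{equation}\label{expo}
\beta-2\sigma\gamma<\gamma-2\sigma.
\end{equation}
Fix $\gamma_1\in(\gamma,2\sigma)$. Let $\eta\in(0,1/20)$ be small, depending only on $n,s,\gamma,\gamma_1$, and let $M:=6/\eta$. For $\tau\in[0,1]$ define
$$g(x):=|x_n|^{1/\beta}-M|x'|,\qquad v^\tau:=\max\{\min\{g,\tau\},\tau-1\}.$$
Let $E^\tau$ be the subgraph of the solution with datum $v^\tau$. Its trace at the origin is continuous and nondecreasing in $\tau$. By Theorem~\ref{LAW}(i) at the zero datum and by comparison, the trace is negative for $\tau=0$ and positive for $\tau=1$. Let $\tau_*\in(0,1)$ be its first zero, and set $v^*:=v^{\tau_*}$ and $E^*:=E^{\tau_*}$.

We use the coordinates $Z:=(x',x_{n+1})\in\R^n$ on the wall. Near the origin, and for $\tau$ near $\tau_*$, the set $\{x_n<0\}\setminus E^\tau$ is the gap
$$\{-f(Z)\le x_n<0\},\qquad f(Z):=(x_{n+1}+M|x'|)_+^\beta.$$

\emph{Step 1: an integral bound.} Let $\tau<\tau_*$ be near $\tau_*$, and let $X=qe_{n+1}$ with $q<0$ close enough to $0$. Near $X$, the set $E^\tau$ is the half-space $\{x_n<0\}$. By (K3), $H_{E^\tau}(X)\ge0$, that is,
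$$\int_{E^\tau\cap\{x_n>0\}}\K(X-Y)\,dY\le\int_{\{x_n<0\}\setminus E^\tau}\K(X-Y)\,dY.$$
On the support of $f$ we have $|Z-(0,q)|\ge c|Z|$. So the right side is at most $C+C\int_{B_1}|Z|^{\beta-n-2\sigma}\,dZ<+\infty$. Letting $q\to0$ and $\tau\to\tau_*$, we get
\begin{equation}\label{mass}
\int_{E^*\cap\{x_n>0\}}\K(Y)\,dY<+\infty,\qquad\text{hence}\qquad|E^*\cap\{x_n>0\}\cap\B_r|\le Cr^{n+2\sigma}.
\end{equation}

Let $\rho>0$ be small, and let $E\subseteq E^*+\rho e_{n+1}$ be the subgraph of an $s$-minimal graph in $\omega$. Let $D\supseteq\{x_n\le0\}$ be a smooth closed set that contains $E\cap\B_{4\rho}$. Suppose that $\partial D$ and $\partial E$ touch at $X\in\B_{2\rho}\cap\{x_n>0\}$. Then $H_E(X)=0$ and \eqref{mass} give
\begin{equation}\label{touch}
\int_{D\setminus E}\K(X-Y)\,dY\le|H_D(X)|+C_*,
\end{equation}
with $C_*$ independent of $\rho$.

For $\lambda\in(0,\rho]$ let $\varrho=\varrho(Z):=(|Z|^2+\lambda^2)^{1/2}$. Since $F$ is odd and Lipschitz, the curvature of $\{x_n\le G(Z)\}$ is bounded in absolute value by
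$$C\int|G(Z+Y)+G(Z-Y)-2G(Z)|\,|Y|^{-n-2\sigma}\,dY.$$
For $G=A\varrho^\gamma$ this is at most $CA\varrho^{\gamma-2\sigma}$, and likewise with $\gamma_1$ in place of $\gamma$.

\emph{Step 2: $E^*$ is tangent to the wall.} By \eqref{mass} and the density estimate, $\overline{E^*\cap\B_{4\rho}}\subset\{x_n<\eta\rho\}$ for small $\rho$. Let $A:=\eta\rho^{1-\gamma_1}\ge1$ and $D:=\{x_n\le A\varrho^{\gamma_1}\}$. We decrease $\lambda$, starting from $\rho$. Suppose that $\partial D$ first touches $\overline{E^*\cap\B_{4\rho}}$ for some $\lambda>0$, at a point $X$ with wall coordinates $Z$. Then $\varrho=\varrho(Z)<\rho$, and the $x_n$-coordinate of $X$ is $h:=A\varrho^{\gamma_1}\le\eta\varrho$.

The box with base $B_{\eta\varrho}(Z)$ and $0<x_n<h/4$ lies in $D\cap\B_{2\eta\varrho}(X)$. Since $\gamma_1<2\sigma$, \eqref{mass} shows that at least half of it lies outside $E^*$ when $\rho$ is small. Then \eqref{touch} gives
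$$c\,\eta^{-2\sigma}A\varrho^{\gamma_1-2\sigma}\le CA\varrho^{\gamma_1-2\sigma}+C_*,$$
with $c,C$ independent of $\eta$. This is false if $\eta$, and then $\rho$, is small. Letting $\lambda\to0$, we conclude that $E^*\subseteq\{x_n\le A|Z|^{\gamma_1}\}$ near the origin.

\emph{Step 3: the gap holds the trace.} Since $\gamma<\gamma_1$, for every sufficiently small $\rho$ we have $E^*\cap\B_{5\rho}\subset\{x_n\le\rho^\gamma/2\}$. Let $\tilde v$ be continuous, with
\begin{equation}\label{range}
v^*\le\tilde v\le v^*+\rho\quad\text{in }\R^n,\qquad\tilde v=v^*\quad\text{in }B_{5\rho}.
\end{equation}
Let $u$ be the solution with datum $\tilde v$, and $E$ its subgraph. Then $E^*\subseteq E\subseteq E^*+\rho e_{n+1}$, so $E\cap\B_{4\rho}\subset\{x_n\le\rho^\gamma/2\}$.

Take a smooth $\chi:\R^{n-1}\to[0,1]$, with $\chi=1$ for $|x'|\le1$ and $\chi=0$ for $|x'|\ge2$. Let
$$D:=\Big\{x_n\le\varrho^\gamma\Big(1+\chi\Big(\frac{x'}{\eta\varrho}\Big)\Big)\Big\}\ \subseteq\ D':=\{x_n\le2\varrho^\gamma\}.$$
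Again we decrease $\lambda$ from $\rho$. Suppose that a first contact with $\overline{E\cap\B_{4\rho}}$ occurs for some $\lambda>0$, at a point $X$ with wall coordinates $Z$. Then $\varrho=\varrho(Z)<\rho$, and $\varrho^\gamma\le\eta\varrho/2$ if $\rho$ is small.

Suppose first that $|x'|\le\eta\varrho$ at $X$. Then $X\in\partial D'$. The cutoff vanishes over the ball of radius $\eta\varrho$ centered at $Z+6\eta\varrho\,e_1$. Hence $D'\setminus D$ contains a set of measure $c\varrho^\gamma(\eta\varrho)^n$ within distance $C\eta\varrho$ of $X$. By \eqref{touch}, applied to $D'$,
$$c\,\eta^{-2\sigma}\varrho^{\gamma-2\sigma}\le C\varrho^{\gamma-2\sigma}+C_*,$$
with $c,C$ independent of $\eta$. This is again false.

Suppose instead that $|x'|>\eta\varrho$ at $X$. On $B_{\varrho^\gamma}(Z)$ we have $|x'|\ge\eta\varrho/2$ and $|x_{n+1}|\le2\varrho$, so $f\ge\varrho^\beta$ by the choice of $M$. Thus $D\setminus E$ contains the box with this base and $-\varrho^\beta<x_n<0$. The box lies within distance $C\varrho^\gamma$ of $X$. By \eqref{touch},
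$$c\,\varrho^{\beta-2\sigma\gamma}\le C(\eta)\,\varrho^{\gamma-2\sigma}+C_*.$$
For small $\rho$ this contradicts \eqref{expo}.

Letting $\lambda\to0$, we get $E\cap\B_{4\rho}\subseteq\{x_n\le2|Z|^\gamma\}$. In particular $u(x_ne_n)\le0$ for small $x_n>0$. Since $E\supseteq E^*$, the trace of $u$ at the origin equals $0=\tilde v(0)$. So $u$ is continuous at the origin whenever \eqref{range} holds.

Finally, we take $\rho\le d/6$, $t_0:=\rho/2$ and $v:=v^*+t_0\chi_0$. Here $\chi_0:\R^n\to[0,1]$ is smooth, vanishes in $B_{5\rho}$ and equals $1$ outside $B_{6\rho}$. Then $v+\psi$ satisfies \eqref{range} for every $\psi$ as in the statement.
\end{proof}

\appendix

\section{Proof of Proposition~\ref{LIN}}\label{A:LIN}

Let $K_p(x,y):=\K(x-y,\,p\cdot(x-y))$ and $\mathcal L\zeta(x):=\mathrm{p.v.}\int(\zeta(x)-\zeta(y))K_p(x,y)\,dy$. After a linear change of variables preserving $\R^n_+$, the operator $\mathcal L$ is a multiple of $(-\Delta)^\sigma$. In particular $\mathcal LP=0$ in $\R^n_+$. By scaling, we work at $r=1$. We set
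$$d_R:=\e_R^\theta\|w\|_R+b_R,\qquad\e:=\e_8,\qquad T:=b_8+\sum_{R\ge8}R^{-1-2\sigma}\|w\|_R.$$
The assumptions of Section~\ref{S:LIN} give
\begin{gather}
|K-K_p|\le C\e_RR\,|x-y|^{-n-2\sigma-1}\quad\text{in }B_R\times B_R,\label{k1}\\
R^{-n}\int_{B_R\setminus\R^n_+}|w|\le C\big(\e_R^{1/2}\|w\|_R+b_R\big)\le Cd_R.\label{ext}
\end{gather}
Both are trivial when $\e_R=1$. When $\e<1$, we also have
\begin{equation}\label{k2}
\begin{split}
&K\ge c\,(|x-y|+\e)^{-n-2\sigma}\quad\text{in }B_8\times B_8,\\
&\osc_{B_6}K(\cdot,y)+\osc_{B_6}K_p(\cdot,y)\le C|y|^{-n-2\sigma-1}\quad\text{for }|y|>8.
\end{split}
\end{equation}

\subsection*{Energy estimates}
Assume that $\e$ is small. Let $V$ be the Lipschitz function given at scale $8$, and let $W:=w-V$, which vanishes in $B_8\setminus\omega$. Define
$$\E(g,\xi):=\frac12\iint_{B_8\times B_8}K(x,y)\,(g(x)-g(y))(\xi(x)-\xi(y))\,dx\,dy.$$
For test functions supported in $B_6$, equation \eqref{weak} reads
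\begin{equation}\label{loc}
\E(w,\xi)=\int\xi\,(f-kw),
\end{equation}
where $f(x):=\int_{|y|>8}K(x,y)w(y)\,dy$ and $k(x):=\int_{|y|>8}K(x,y)\,dy\le C$. By \eqref{k2}, $\osc_{B_6}f\le CT$.

Let $\eta\in C^\infty_c(B_6)$ equal $1$ in $B_5$, and set $A^2:=\E(W\eta,W\eta)$. This is finite, because $K|w(x)-w(y)|\le C|x-y|^{-n-s}$ and $W\in W^{s,1}(B_8)\cap L^\infty(B_8)$. Testing \eqref{loc} with a fixed bump supported in $B_{1/2}(e_n)$ gives $\sup_{B_6}|f|\le C(A+T)$. Next we test with $W\eta^2$. We have $|\E(V,W\eta^2)|\le CT(A+T)$ and
$$\E(W,W\eta^2)=A^2-\frac12\iint_{B_8\times B_8}K\,W(x)W(y)\,(\eta(x)-\eta(y))^2\ge A^2-CT^2.$$
Hence $A^2\le CT(A+T)$, and so
\begin{equation}\label{cacc}
A+\sup_{B_6}|f|\le CT.
\end{equation}

Let $10\e\le\rho\le1/100$. By \eqref{k2} and \eqref{cacc},
$$\iint_{(B_5\times B_5)\cap\{|x-y|<20\rho\}}|W(x)-W(y)|^2\le C\rho^{n+2\sigma}T^2.$$
Since $W=0$ in $B_8\cap\{x_n<-\rho\}$, it follows that
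\begin{equation}\label{strip}
\|W\|_{L^2(B_4\cap\{|x_n|<10\rho\})}+\|W*\mathsf m-W\|_{L^2(B_4)}\le C\rho^\sigma T
\end{equation}
for every probability density $\mathsf m\le C\rho^{-n}$ supported in $B_{3\rho}$.

\subsection*{Approximation by the flat equation}

\begin{lemma}\label{ATOM}
Let $\zeta\in C^\sigma(\R^n)$ vanish outside $B_1\cap\R^n_+$. Assume that $\int\zeta=0$ and $\|\zeta\|_{C^\sigma(\R^n)}+\|\mathcal L\zeta\|_{L^\infty(\R^n_+)}\le1$. Then
$$\Big|\int_{\R^n_+}w\,\mathcal L\zeta\Big|\le C\Delta,\qquad\text{where }\Delta:=\sum_{R\ge8}R^{-2\sigma-\frac12}\,d_R.$$
\end{lemma}

\begin{proof}
By \eqref{slow}, $\e^\theta T\le C\Delta$. Since $\int\zeta=0$, we have $|\mathcal L\zeta|\le C(1+|x|)^{-n-2\sigma-1}$ in $\R^n_+$, so the left side is at most $CT$. We may therefore assume that $\e$ is small. Let
$$\lambda:=\e^{1/4},\qquad\rho:=\lambda^{(1-\sigma)/2}=\e^{2\theta},\qquad\xi:=\zeta*\mathsf m,$$
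where $\mathsf m$ is a standard mollifier supported in $B_\rho(2\rho e_n)$. Then $\xi\in C^\infty_c(\omega\cap B_2)$ and $\int\xi=0$.

\emph{Step 1: $|\int_{\R^n}w\,\mathcal L\xi|\le C\Delta$.} We compare this integral with \eqref{loc}, term by term. Let $f_p,k_p$ be defined as $f,k$, with the kernel $K_p$. By \eqref{k1}, \eqref{k2} and \eqref{slow},
\begin{align*}
\Big|\int\xi\,(f-f_p)\Big|&\le C\osc_{B_2}(f-f_p)\le C\sum_{R\ge8}R^{-2\sigma}\min\{\e_R,R^{-1}\}\,\|w\|_R\le C\Delta,\\
\Big|\int\xi\,(k-k_p)\,w\Big|&\le CT\sum_{R\ge8}R^{-2\sigma}\e_R\le C\e T.
\end{align*}
On the pairs in $B_8\times B_8$ with $|x-y|>\lambda$, replacing $K$ by $K_p$ costs at most $C\e\lambda^{-3}T$, by \eqref{k1}. The pairs with $|x-y|<\lambda$ contribute at most $C\rho^{-1}\lambda^{1-\sigma}T$ to $\E(w,\xi)$, by \eqref{cacc} and the Cauchy--Schwarz inequality. They contribute at most $C\rho^{-2}\lambda^{2-2\sigma}T$ to $\int w\,\mathcal L\xi$, since $|D^2\xi|\le C\rho^{-2}$. Each of these three errors is at most $C\rho T\le C\Delta$.

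\emph{Step 2: $|\int_{\R^n}w\,\mathcal L\xi-\int_{\R^n_+}w\,\mathcal L\zeta|\le C\Delta$.} The $C^\sigma$ bound gives $|\mathcal L\xi|\le C\rho^{-\sigma}$ everywhere, and $|\mathcal L\xi|\le C|x_n|^{-\sigma}$ for $x_n<0$. For $x_n>3\rho$ we have $\mathcal L\xi=(\mathcal L\zeta)*\mathsf m$. In particular $\|\mathcal L\xi\|_{L^1(B_4)}\le C$. Let $\chi\in C^\infty_c(B_{7/2})$ equal $1$ in $B_3$, and split $w=\chi V+(1-\chi)w+\chi W$.

The term $\chi V$ contributes at most $Cb_8$.

For $|x|\ge3$ we have $|\mathcal L\xi|+\rho^{-1}|\mathcal L\xi-\mathcal L\zeta|\le C|x|^{-n-2\sigma-1}$. By \eqref{ext}, the term $(1-\chi)w$ thus contributes at most $C\rho T+C\Delta$.

By \eqref{strip}, the part of $\chi W$ in $\{|x_n|<6\rho\}$ has $L^1$ norm at most $C\rho^{\sigma+1/2}T$. So it contributes at most $C\rho^{1/2}T=C\e^\theta T$. For the remaining part $W_1$, and with $\check{\mathsf m}(x):=\mathsf m(-x)$, \eqref{strip} gives
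$$\Big|\int W_1\,(\mathcal L\xi-\mathcal L\zeta)\Big|\le\|W_1*\check{\mathsf m}-W_1\|_{L^1}\le C\rho^\sigma T.\qedhere$$
\end{proof}

\subsection*{Duality}
Let $|g|\le1$ be supported in $B_2\cap\R^n_+$, with $\int gP=0$. Let $\zeta$ be its Green potential in $\R^n_+$, extended by zero, so that $\mathcal L\zeta=g$ in $\R^n_+$. Up to the linear change of variables, the Green function is \cite{BGR,FW}
$$c\,(x_ny_n)^\sigma\int_0^1q^{\sigma-1}\big(|x-y|^2+4q\,x_ny_n\big)^{-n/2}\,dq.$$
Thus $\zeta$ is bounded, and $\|\zeta\|_{C^\sigma(B_{64})}\le C$ by boundary regularity~\cite{RS}. Expanding the last integral at $y=0$ and using $\int gP=0$, we find that $\zeta=PQ$ for $|x|\ge4$, where $|D^iQ|\le C_i|x|^{-n-1-i}$ in $\R^n_+$.

We note that, by the product rule and since $1+\sigma>2\sigma$, the functions $\mathcal L(\chi\zeta)$ and $\mathcal L(\chi P)$ are bounded in $\R^n_+$ for every $\chi\in C^\infty_c(\R^n)$.

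Now fix $\chi\in C^\infty_c(B_1)$, with $0\le\chi\le1$ and $\chi=1$ in $B_{1/2}$, and let $\chi_R:=\chi(\cdot/R)$. For large $R$,
$$0=R^\sigma\int g\,\chi_RP=\int\zeta(x)\,\mathcal L(\chi P)(x/R)\,dx.$$
The function $\mathcal L(\chi P)=\mathcal L((\chi-1)P)$ has a positive limit at $0$ from $\R^n_+$, and $\zeta\in L^1$. Letting $R\to+\infty$, we get $\int\zeta=0$. Hence $\mu_R:=\int\chi_R\zeta=O(R^{\sigma-1})$.

Fix $\xi_0\in C^\infty_c(B_1\cap\R^n_+)$ with $\int\xi_0=1$. Define
$$Z_R:=\chi_R\zeta-\mu_RR^{-n}\xi_0(\cdot/R),\qquad\zeta_{32}:=Z_{32},\qquad\zeta_R:=Z_R-Z_{R/2}\quad\text{for }R=64,128,\dots$$
By the above, $R^{n+1-\sigma}\zeta_R(R\,\cdot)/C$ satisfies the assumptions of Lemma~\ref{ATOM}. In particular $|\mathcal L\zeta_R|\le CR^{-n-1-\sigma}(1+|x|/R)^{-n-2\sigma-1}$ in $\R^n_+$. Therefore the series $g=\sum_{R\ge32}\mathcal L\zeta_R$ converges in $L^1(\R^n_+,(1+|x|)\,dx)$. We apply Lemma~\ref{ATOM} at each scale. Since $2\sigma+\frac12>1+\sigma$,
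$$\Big|\int wg\Big|\le C\sum_{R\ge32}R^{-1-\sigma}\sum_{R'\ge R}(R/R')^{2\sigma+\frac12}\,d_{R'}\le CS_1.$$
By duality, $\inf_a\|w-aP\|_{L^1(B_2\cap\R^n_+)}\le CS_1$. Together with \eqref{ext}, this proves the first estimate in \eqref{exc}, and hence \eqref{coef}.

\subsection*{Conclusion}
By \eqref{coef} and the definition of $S_R$, we have $N_R\le CR^{1+\sigma}N_1$ for $R=2^i\ge1$. Let $\rho$ be a small constant. If $10\e\le\rho$, then \eqref{strip} and the first estimate in \eqref{exc} give
$$\|w\|_1\le C(\rho)N_1+C\rho^\sigma\sum_{R\ge8}R^{-1-2\sigma}\|w\|_R.$$
If $10\e>\rho$, this holds as well, since $S_1\ge\e_1^\theta\|w\|_1$ and $\e_1\ge\e/8$. Let $\Theta:=\sup_{R=2^i\ge1}R^{-2}\|w\|_R$, which is finite. We apply the last inequality at every scale $2^i$. Since $1+2\sigma>2>1+\sigma$, we get $\Theta\le C(\rho)N_1+C\rho^\sigma\Theta$. Hence $\Theta\le CN_1$, which contains the second estimate in \eqref{exc}. It also gives $T\le CN_1$, so \eqref{tail} follows from \eqref{cacc}.\qed

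\section{The linearized equation, and proof of Lemma~\ref{DER}}\label{A:UNI}

Let $K_t$ be the kernel in \eqref{weak} for the pair $u_0,u_t$. Let $\E_t$ be the corresponding form, now on the whole of $\R^n\times\R^n$. The function $\psi_t:=\chi_\omega(u_t-u_0)/t$ is bounded by $\sup|\varphi|$ and satisfies
\begin{equation}\label{lin}
\E_t(\psi_t,\xi)=\iint K_t(x,y)\,\xi(x)\,\varphi(y)\,dx\,dy.
\end{equation}
Taking $\xi=\psi_t$ gives $\E_t(\psi_t,\psi_t)\le C$. As $t\to0$, $K_t\to K_0$ uniformly away from the diagonal. For $\xi\in C^\infty_c(\omega)$, the pairs with $|x-y|<\lambda$ contribute $O(\lambda^{1-\sigma})$ to \eqref{lin}, uniformly in $t$. Hence every weak-$*$ limit of $\psi_t$ is bounded, vanishes outside $\omega$, has finite $\E_0$-energy, and solves \eqref{lin} with $t=0$ for all $\xi\in C^\infty_c(\omega)$.

It remains to prove that there is only one such function. Let $\psi$ be the difference of two of them. By (K2), $K_0$ is comparable to $|x-y|^{-n-2\sigma}$ on compact subsets of $\omega$. By mollification, we deduce that $\E_0(\psi,\psi\eta)=0$ for every Lipschitz $\eta$ with compact support in $\omega$. We now remove the cutoff. For $0\le\eta\le1$,
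\begin{equation}\label{cut}
\E_0(\psi\eta,\psi\eta)\le2\,\E_0(\psi,\psi)+\iint K_0(x,y)\,\psi(x)^2\,(\eta(x)-\eta(y))^2\,dx\,dy.
\end{equation}
Moreover, a sequence with bounded energy that converges pointwise also converges weakly for $\E_0$. Let $\Lambda(q):=\min\{1,(q-1)_+\}$.

\emph{Points of continuity.} Let $r(x):=\dist(x,\Sigma_0)$ and $\eta_\delta:=\Lambda(r/\delta)$, with $\eta_\delta:=1$ if $\Sigma_0$ is empty. By Lemma~\ref{DIFF}(ii), $|u_0(x)-v(z)|\le C|x-z|$ for all $z\in\Sigma_0$. Hence $\int_{\R^n\setminus\omega}K_0(x,y)\,dy\ge c\,r(x)^{-2\sigma}$ for $x\in\omega$, and so
$$\int\psi^2\,r^{-2\sigma}\le C\,\E_0(\psi,\psi).$$
On the other hand, $\int K_0(x,y)(\eta_\delta(x)-\eta_\delta(y))^2\,dy\le Cr(x)^{-2\sigma}$. By \eqref{cut}, the functions $\psi^\delta:=\psi\eta_\delta$ have bounded energy. It is therefore enough to show that $\E_0(\psi,\psi^\delta)=0$ for each fixed $\delta$.

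\emph{Points of discontinuity.} Let $d(x):=\dist(x,\R^n\setminus\omega)$, $D:=d^{1/(1+\sigma)}$ and $\tilde\eta_\rho:=\Lambda(D/\rho)$. We know that $\E_0(\psi,\psi^\delta\tilde\eta_\rho)=0$. So it suffices to bound the last term of \eqref{cut}, for $\psi^\delta$ and $\tilde\eta_\rho$, uniformly as $\rho\to0$.

Let $X,Y$ be the points of the graph of $u_0$ above $x,y$, and let $c>0$ be small. The pairs with $|X-Y|\ge c$ give a bounded contribution. The other pairs that contribute lie close to the trace above the compact set $\partial\omega\cap\{r\ge\delta/2\}$. By (K6), they lie in finitely many hypersurfaces $\mathcal M\subset\overline\omega\times\R$ of class $C^{1,\sigma}$.

On $\mathcal M$, the function $d$ is nonnegative and of class $C^{1,\sigma}$. Hence, after shrinking $\mathcal M$, we have $|\nabla_{\mathcal M}d|\le Cd^{\sigma/(1+\sigma)}=CD^\sigma$. So $D$ is Lipschitz on $\mathcal M$. Since $\nabla d$ is a horizontal unit vector, the unit normal $\nu$ to $\mathcal M$ satisfies $|\nu_{n+1}|\le|\nabla_{\mathcal M}d|\le CD^\sigma$. Also, $dy=|\nu_{n+1}|\,d\mathcal H^n(Y)$. If $D(x)\le2\rho$, the integral in $y$ over these pairs is thus at most
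$$C\int_{\mathcal M}\min\Big\{1,\frac{|X-Y|^2}{\rho^2}\Big\}\,\frac{(\rho+|X-Y|)^\sigma}{|X-Y|^{n+2\sigma}}\,d\mathcal H^n(Y)\le C\rho^{-\sigma}.$$
In every pair that contributes, one of the two points lies in $\omega\cap\{D\le2\rho\}$, a set of measure at most $C\rho^{1+\sigma}$. Since $\psi$ is bounded, these pairs contribute at most $C\rho$.

We conclude that $\E_0(\psi,\psi)=0$, and hence $\psi=0$. The limit of $\psi_t$ is therefore unique, and it is linear in $\varphi$ because \eqref{lin} with $t=0$ is linear.\qed

\end{document}
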